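\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\par\noindent{\em Proof:}}{\nopagebreak\hfill$\Box$\par\medskip}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}

\title{Optimal online LP-rounding for facility-location problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an LP-rounding algorithm for metric uncapacitated facility location
that reads the fractional openings one at a time, in any order, and decides on
each of them irrevocably. Let $\gamma_1\approx1.463$ be the solution of
$\gamma=1+2e^{-\gamma}$. For every $\gamma\ge\gamma_1$, each facility is opened
with probability at most $\gamma$ times its fractional opening, and each client
pays in expectation at most $1+2e^{-\gamma}$ times its fractional connection
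cost. Byrka, Ghodsi and Srinivasan proved such bounds for an offline algorithm
that needs $\gamma\ge1.678$, and the recent algorithms that reach $\gamma_1$ are
also offline. Our bounds hold for all concave connection costs at once, and
they extend, with the best possible constants, to all powers $p\ge1$ of the
distance.

As a consequence, we obtain a $(\gamma_1+\epsilon)$-approximation algorithm for
$2$-stage stochastic facility location, even in the per-scenario setting. This
is optimal up to $\epsilon$ unless $P=NP$. The previous ratios were $1.86$ in
the standard setting and $2.3613$ in the per-scenario setting. The new ratio
holds for any number of stages.
\end{abstract}

\section{Introduction}

An instance of the Uncapacitated Facility Location problem (UFL) consists of
facilities $\F$ and clients $\C$ in a metric space with distances $c_{ij}$,
together with opening costs $f_i\ge0$. A solution is a nonempty set
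$S\subseteq\F$. It costs $\sum_{i\in S}f_i+\sum_{j\in\C}c(j,S)$, where $c(j,S)$
is the distance from $j$ to the nearest member of $S$. We ask how well a
fractional solution can be rounded when it is revealed only gradually, as
happens in stochastic optimization.

Guha and Khuller~\cite{GK} showed that UFL is hard to approximate below the
solution $\gamma_1\approx1.463$ of $\gamma=1+2e^{-\gamma}$; see~\cite{Vygen}
for a proof under $P\ne NP$. Building on~\cite{CS,BA}, Byrka, Ghodsi and
Srinivasan~\cite[Theorem~2.5]{BGS} proved that, for $1<\gamma<2$, any
fractional solution can be rounded with an expected loss of $\gamma$ on each
facility and of
\[
\max\left\{1+2e^{-\gamma},\ \frac{e^{-1}+e^{-\gamma}}{1-1/\gamma}\right\}
\]
on each client. The first term, which is the best possible, is the larger one
for $\gamma\ge1.678$. Their approximation ratio is $1.575$. Li~\cite{Li} later
obtained $1.488$. In 2026, OpenAI~\cite{OAI} refined the iterative rounding of
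Byrka et al.~\cite{BGH} to the factors $(1,1+2/e+\epsilon)$, which yields the
ratio $\gamma_1+\epsilon$. Hajiaghayi, Mahdian and Mirrokni~\cite{HMM} removed
the $\epsilon$. All of these algorithms use the whole fractional solution to
decide on a single facility.

Our main result, Theorem~\ref{thm:main}, attains the factors
$(\gamma,1+2e^{-\gamma})$ \emph{online}, for every $\gamma\ge\gamma_1$. The
decision on a facility depends only on the facilities that precede it, and the
connection bound holds after every prefix. The algorithm opens a facility with
probability proportional to a fixed power of its distance from the facilities
already open. The proof is elementary and does not use~\cite{OAI,HMM}. For
ordinary offline UFL we match their ratio up to $\epsilon$, and no smaller
constant is possible. Their method also covers $1\le\gamma<\gamma_1$ offline,
a range that we leave open in the online setting.

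The same random solution is good for every concave function of the distance.
This improves the ratio for concave connection costs, and for facility location
with penalties, from $1.488$~\cite{BL} to $\gamma_1+\epsilon$. For $p$-th
powers of distances we obtain, up to $\epsilon$, the solution $\gamma_p$ of
$\gamma=1+(3^p-1)e^{-\gamma}$. Offline, the ratio $\gamma_2\approx2.04$ is due
to Fernandes et al.~\cite{FMMP}.

Our main application is $2$-stage stochastic facility location, where some
facilities are bought before the set of clients is known. Improving
on~\cite{SS06,Sri}, the paper~\cite{BGS} gave ratio $2.2975$ for the expected
cost, and ratio $2.4957$ when each scenario is compared with its own fractional
cost (see also~\cite{BS}). The best ratios we know of in these two settings are
$1.86$, by Ye and Zhang~\cite{YZ}, and $2.3613$, by Wu, Du and Xu~\cite{WDX}.
We reduce both to $\gamma_1+\epsilon$, and show that the integrality gap of the
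natural relaxation is exactly $\gamma_1$. The stochastic problem thus has the
same approximation threshold as UFL. This remains true with more stages,
whereas the loss in the multi-stage rounding of Swamy and Shmoys~\cite{SS05}
grows with their number.

Several ingredients come from earlier work. Opening facilities with
distance-dependent probabilities goes back to Meyerson~\cite{Mey}, and sampling
by powers of the distance is familiar from $k$-means++~\cite{AV}. Tuning an
online rule to the distribution of its own state appears in the work of
Alaei~\cite{Alaei}. Our charges $(a-c_{ij})^+$ have the form of the
contributions in dual fitting~\cite{JMMSV}. The passage from $\gamma_1$ to
larger $\gamma$ is the usual augmentation step~\cite{MYZ,HMM}. The
polynomial-time implementation uses the extreme-point technique of Buchbinder
and Feldman~\cite{BF}; a related support reduction is used in~\cite{OAI}.
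Online rounding for facility location has been studied, with larger losses, by
Lattanzi, Panigrahi and Svensson~\cite{LPS}.

\section{Uncapacitated Facility Location problem}

Fix $p\ge1$. Ordinary distances correspond to $p=1$. Define $\gamma_p$, $T$ and
$\kappa$ by
\begin{equation}\label{eq:param}
\gamma_p=1+(3^p-1)e^{-\gamma_p},\qquad T=\gamma_p-1,\qquad
\kappa=\frac{2p}{3T}.
\end{equation}
For $p=1$ we have $T\approx0.463$ and $\kappa\approx1.440$. We write $u^+$ for
$\max\{u,0\}$.

The input is a sequence of \emph{offers} $i=1,2,\ldots$ in a finite metric
space $(V,c)$. Offer $i$ consists of a location in $V$ and a value $y_i>0$, and
accepting it opens a facility at that location. Locations may repeat. The
sequence is not known in advance, but it does not depend on the random choices
of the algorithm. For $\gamma\ge\gamma_p$, the distance-sampling algorithm
$DS(\gamma)$ treats the offers as follows.

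\begin{enumerate}
\item Put $\overline y_i=\gamma_py_i$. When the running sum of these values
reaches $1$, split the current offer in two if necessary, so that
$\overline y_1+\cdots+\overline y_b=1$ for some index $b$. Offers up to this
point are called \emph{seeds}.
\item Accept a seed $i$ with probability
$\overline y_i/(1-\sum_{k<i}\overline y_k)$ if this step has accepted no
earlier seed, and reject it otherwise.
\item For $i>b$, let $S_{i-1}$ be the set of earlier offers accepted in
Steps~2 and~3, and let $D_i=c(i,S_{i-1})$. Accept $i$ with probability
$\min\{1,z_iD_i^\kappa\}$, where the number $z_i$ is defined below.
\item In addition, accept every offer independently with probability
$\min\{1,(\gamma-\gamma_p)y_i\}$. Steps~2 and~3 ignore these acceptances.
\end{enumerate}

Step~2 accepts seed $i$ with overall probability $\overline y_i$, and $S_b$
always has exactly one element. We let $O_t\supseteq S_t$ be the set of all
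accepted offers among the first $t$.

\paragraph{Choice of the weights.}
The distribution of $D_i$ is determined by the first $i$ offers. The function
$z\mapsto E[\min\{1,zD_i^\kappa\}]$ is continuous, starts at $0$, and equals
$\Pr[D_i>0]$ for all large $z$. We let $z_i$ be the least $z\ge0$ with
\[
E[\min\{1,zD_i^\kappa\}]=\min\{\overline y_i,\ \Pr[D_i>0]\}.
\]
In particular, $z_i$ is not random. Call an offer $i>b$ \emph{saturated} if
$\Pr[D_i>0]<\overline y_i$. Let $\pi_i=\Pr[i\in S_i]$. Then
$\pi_i\le\overline y_i$ for every offer, and
\begin{equation}\label{eq:calib}
\pi_i=\overline y_i\ \text{ if $i$ is not saturated},\qquad
\Pr[c(i,S_i)=0]=1\ \text{ if $i$ is saturated}.
\end{equation}

\paragraph{Cost functions and LP relaxation.}
A function $g:[0,\infty)\to[0,\infty)$ is \emph{$p$-admissible} if it is
nondecreasing and $g(r)/r^p$ is nonincreasing for $r>0$. The function $r^p$ is
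$p$-admissible, and every nonnegative nondecreasing concave function is
$1$-admissible. If client $j$ pays $g_j(r)$ for a connection of length $r$, the
standard relaxation is
\begin{equation}\label{eq:lp}
\min\Big\{\sum_if_iy_i+\sum_{i,j}g_j(c_{ij})x_{ij}\ :\
\sum_ix_{ij}=1\ \ \forall j,\quad 0\le x_{ij}\le y_i\ \ \forall i,j\Big\}.
\end{equation}
To round a solution, we present its nonzero $y_i$ as offers. The algorithm sees
neither $x$, nor the clients, nor the costs $f_i$ and $g_j$.

\subsection{Analysis}

Fix a point $j\in V$, a $p$-admissible function $g$, and an index $t$ with
$\sum_{i\le t}y_i\ge1$. Since $\gamma_p>1$, we have $t>b$. If $g$ vanishes at a
positive argument then it vanishes everywhere, so we assume $g(r)>0$ for $r>0$.
Write
\[
d_i=c_{ij},\qquad M=\{d_1,\ldots,d_t\},\qquad
X_k=c(j,S_k),\qquad G_k=g(X_k)\qquad(b\le k\le t).
\]
Apart from (\ref{eq:calib}), we need only the following property of Step~3.

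\begin{lemma}\label{lem:sandwich}
For $b<i\le t$ and every $r$ with $\Pr[X_{i-1}=r]>0$,
\[
\min\{1,z_i((r-d_i)^+)^\kappa\}\ \le\ \Pr[i\in S_i\mid X_{i-1}=r]\ \le\
z_i(r+d_i)^\kappa .
\]
\end{lemma}
\begin{proof}
The triangle inequality gives $|D_i-X_{i-1}|\le d_i$.
\end{proof}

We will give $j$ a budget $a$ and charge it $(a-g(d_i))^+$ for every
$i\in S_t$. The aim is to show that these charges and the connection cost
together have expectation at most $\gamma_pa$. For $a\ge0$ and $b<i\le t$,
define
\[
w_i(a)=\max_{m\in M,\ m\ge d_i}(2m)^\kappa(a-g(m))^+,\qquad
\Omega(a)=\sum_{b<i\le t}z_iw_i(a).
\]
Let $a_{\max}$ be the largest value that $G_t$ takes with positive probability.
From now on, $a$ is the largest number in $[0,a_{\max}]$ with
$\Omega(a)\le Ta$, and $\tau_i=z_iw_i(a)$. The function $\Omega$ is continuous
and vanishes in a neighborhood of $0$. Hence $a$ exists, and
\begin{equation}\label{eq:budget}
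\sum_{b<i\le t}\tau_i\le Ta;\qquad
\text{if $a<a_{\max}$, then equality holds and $a>0$.}
\end{equation}
The numbers $a$ and $\tau_i$ are not random, and they are used only in the
analysis.

We spend each $\tau_i$ in one of two ways. If $G_{i-1}<a$, it pays for the risk
of opening a second facility close to $j$. If $G_{i-1}>a$, it pays for the risk
that $j$ ends up far from all open facilities.

\begin{lemma}\label{lem:near}
$\displaystyle E[\min\{G_t,a\}]+\sum_{i\le t}\pi_i(a-g(d_i))^+
\le a+\sum_{b<i\le t}\tau_i\Pr[G_{i-1}<a]$.
\end{lemma}
\begin{proof}
Put $\lambda_i=(a-g(d_i))^+$. For $b\le k\le t$ let
\[
Y_k=\min\{G_k,a\}+\sum_{i\in S_k}\lambda_i
   =a-\max_{i\in S_k}\lambda_i+\sum_{i\in S_k}\lambda_i .
\]
The left side of the lemma is $E[Y_t]$. Since $|S_b|=1$, we have $Y_b=a$.

Let $i>b$, condition on $X_{i-1}=r$, and put $m=\max\{r,d_i\}$. If
$i\notin S_i$, then $Y_i=Y_{i-1}$. If $i\in S_i$, then
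\[
Y_i-Y_{i-1}=\min\{\lambda_i,(a-g(r))^+\}=(a-g(m))^+,
\]
which is zero unless $g(r)<a$. By Lemma~\ref{lem:sandwich}, the second case has
conditional probability at most $z_i(2m)^\kappa$. Hence
$E[Y_i-Y_{i-1}]\le z_iw_i(a)\Pr[G_{i-1}<a]$. Summing over $i$ proves the lemma.
\end{proof}

The parameters (\ref{eq:param}) are chosen for the next inequality, which is
tight at $u=\gamma_p$, $\xi=1$. It is proved in Appendix~\ref{app:ineq}.

\begin{lemma}\label{lem:ineq}
For all $u,\xi\ge0$ we have $(u-T\xi^\kappa)(1+2\xi)^p\le u+T(e^u-1)$.
\end{lemma}

\begin{lemma}\label{lem:far}
$\displaystyle E[(G_t-a)^+]\le\sum_{b<i\le t}\tau_i\Pr[G_{i-1}>a]$.
\end{lemma}
\begin{proof}
If $a=a_{\max}$, the left side is zero. By (\ref{eq:budget}) we may therefore
assume $\sum_i\tau_i=Ta>0$. Call $r\in M$ \emph{far} if $g(r)>a$. If
$\tau_i>0$, then $g(d_i)<a$, so $d_i$ is smaller than every far $r$. For far
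$r$ define
\[
\theta(r)=\min_{i:\ \tau_i>0}\frac{(r-d_i)^\kappa}{w_i(a)} .
\]
This is positive and nondecreasing in $r$. For $s\ge0$ let
$\phi_s(r)=e^{s\theta(r)}$ if $r$ is far, and $\phi_s(r)=0$ otherwise. Each
$\phi_s$ is nondecreasing on $M$. We claim that
\begin{equation}\label{eq:step}
E[\phi_{s+\tau_i}(X_i)]\le E[\phi_s(X_{i-1})]\qquad(b<i\le t,\ s\ge0).
\end{equation}
If $\tau_i=0$, this follows from $X_i\le X_{i-1}$. If $\tau_i>0$, condition on
$X_{i-1}=r$. Then $X_i$ is far only if $r$ is far and $i\notin S_i$, and in
that case $X_i=r$. For far $r$, Lemma~\ref{lem:sandwich} bounds the conditional
probability of $i\notin S_i$ by
$\exp(-z_i(r-d_i)^\kappa)\le e^{-\tau_i\theta(r)}$. This proves
(\ref{eq:step}).

Let $\sigma_i=\tau_i+\cdots+\tau_t$ and $\sigma_{t+1}=0$. Applying
(\ref{eq:step}) to the offers $i,\ldots,t$ in turn gives
\[
\Pr[G_{i-1}>a]=E[\phi_0(X_{i-1})]\ge E[\phi_{\sigma_i}(X_t)] .
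\]
It therefore suffices to show that
$\sum_i\tau_i\phi_{\sigma_i}(r)\ge g(r)-a$ for every far $r$.

Fix a far $r$, and put $\theta=\theta(r)$ and $u=\theta Ta$. The intervals
$[\sigma_{i+1},\sigma_i]$ have lengths $\tau_i$ and cover $[0,Ta]$, so
\begin{equation}\label{eq:integral}
\sum_i\tau_ie^{\theta\sigma_i}\ \ge\ \int_0^{Ta}e^{\theta s}\,ds
=\frac{e^u-1}{\theta}.
\end{equation}
Let $i$ attain the minimum in $\theta(r)$, and let $m$ attain the maximum in
$w_i(a)$. Then $m>0$, $m\ge d_i$ and $g(m)<a<g(r)$, so $m<r$. With
$\xi=(r-m)/(2m)$ we get
\[
\theta=\frac{(r-d_i)^\kappa}{(2m)^\kappa(a-g(m))}\ge\frac{\xi^\kappa}{a-g(m)},
\qquad\text{that is,}\qquad
g(m)\le a-\frac{\xi^\kappa}{\theta}=\frac au\,(u-T\xi^\kappa).
\]
Since $r/m=1+2\xi$, admissibility and Lemma~\ref{lem:ineq} give
\[
g(r)\le(1+2\xi)^pg(m)\le\frac au\big(u+T(e^u-1)\big)=a+\frac{e^u-1}{\theta}.
\]
Together with (\ref{eq:integral}), this is the required bound.
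\end{proof}

\begin{theorem}\label{thm:main}
Let $p\ge1$ and $\gamma\ge\gamma_p$. The online algorithm $DS(\gamma)$ accepts
each offer $i$ with probability at most $\gamma y_i$. Moreover, let
$x_1,\ldots,x_t$ be any numbers with $0\le x_i\le y_i$ and
$\sum_{i\le t}x_i=1$. Then $O_t$ is always nonempty, and for every $j\in V$ and
every $p$-admissible $g$,
\[
E\big[g(c(j,O_t))\big]\ \le\
\big(1+(3^p-1)e^{-\gamma}\big)\sum_{i\le t}x_i\,g(c_{ij}).
\]
\end{theorem}
\begin{proof}
The acceptance probability is at most
$\pi_i+(\gamma-\gamma_p)y_i\le\gamma y_i$. For the offer split in Step~1, we
add the bounds for its two parts and divide its $x_i$ proportionally between
them. The set $O_t$ is nonempty because it contains $S_b$.

Let $C=\sum_{i\le t}x_ig(d_i)$. Adding Lemmas~\ref{lem:near} and~\ref{lem:far}
and using (\ref{eq:budget}), we obtain
\begin{equation}\label{eq:sum}
E[G_t]+\sum_{i\le t}\pi_i(a-g(d_i))^+\le a+Ta=\gamma_pa .
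\end{equation}
If $i\le t$ is saturated, then $G_t\le g(d_i)$ with probability one, so
$g(d_i)\ge a_{\max}\ge a$. By (\ref{eq:calib}), every offer with $g(d_i)<a$
thus has $\pi_i\ge\gamma_px_i$. Consequently
\[
\sum_{i\le t}\pi_i(a-g(d_i))^+\ge\gamma_p\sum_{i\le t}x_i(a-g(d_i))^+
\ge\gamma_p(a-C).
\]
Substituting this in (\ref{eq:sum}) gives $E[G_t]\le\gamma_pC$, which is the
claim for $\gamma=\gamma_p$.

Now let $\delta=\gamma-\gamma_p>0$. Take Poisson variables $N_1,\ldots,N_t$ with
means $\delta x_i$, independent of each other and of $S_t$. Since
$\Pr[N_i\ge1]\le\min\{1,\delta y_i\}$, we can couple them with Step~4 so that
$i$ is accepted whenever $N_i\ge1$. With probability $e^{-\delta}$ all of them
are zero, and we connect $j$ to $S_t$. Otherwise we connect $j$ to offer $i$
with probability $N_i/\sum_kN_k$. Given their sum, the $N_i$ are multinomial
with probabilities $x_i$, so in this case $i$ is chosen with conditional
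probability $x_i$. The expected cost is at most
\[
e^{-\delta}\gamma_pC+(1-e^{-\delta})C=(1+Te^{-\delta})C
=\big(1+(3^p-1)e^{-\gamma}\big)C .
\]
\end{proof}

The weight $z_i$ depends on the distribution of $S_{i-1}$, whose support may be
exponentially large. The following lemma, proved in Appendix~\ref{app:impl},
removes this obstacle.

\begin{lemma}\label{lem:impl}
Fix a rational $p\ge1$. Suppose that the distances and offers are rational and
that $(V,c)$ is given in advance. For every $\epsilon\in(0,1)$, there is an
online algorithm that satisfies Theorem~\ref{thm:main} with both bounds
multiplied by $1+\epsilon$. It uses coins with rational biases, and its time per
offer is polynomial in $\log(1/\epsilon)$ and the size of the input read so
far. Within this time it also computes, deterministically, the list of all
possible sets $S_i$ with their probabilities.
\end{lemma}

\begin{corollary}
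Facility location in which each client has its own $p$-admissible connection
cost has a deterministic $(\gamma_p+\epsilon)$-approximation algorithm. In
particular, the ratio is $\gamma_1+\epsilon$ for concave connection costs and
for facility location with penalties.
\end{corollary}
\begin{proof}
Round an optimal solution of (\ref{eq:lp}) with $\gamma=\gamma_p$, and return
the cheapest set on the final list. If client $j$ may stay unserved for a
penalty $q_j$, use $g_j(r)=\min\{r,q_j\}$, and compare the result with the
solution that opens nothing.
\end{proof}

\subsection{Optimality of the bound}

The connection factor in Theorem~\ref{thm:main} cannot be lowered for any $p$
or $\gamma$, even offline. This is shown by the covering instances of Guha and
Khuller~\cite{GK}. Take $n=\ell^3$ facilities with $y_i=1/\ell$, and one client
for each set of $\ell$ facilities. A client is at distance $1$ from the
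facilities in its set and at distance $3$ from the others. All remaining
distances are $2$. For $g(r)=r^p$, every client has fractional cost $1$.

Let $S$ be a random set of facilities with $E|S|\le\gamma n/\ell$. By Jensen's
inequality, for large $\ell$, the set of a uniformly random client avoids $S$
with probability at least
\[
E\Big[\big((1-(|S|+\ell)/n)^+\big)^\ell\Big]\ge(1-\gamma/\ell-1/\ell^2)^\ell .
\]
This tends to $e^{-\gamma}$. Some client therefore has expected cost at least
$1+(3^p-1)e^{-\gamma}-o(1)$.

\section{Two-stage stochastic facility location}

In this section $p=1$. In Stage~I, facility $i$ can be opened at cost $f_i^I$.
A scenario $A$ then occurs with probability $P_A$. It specifies a set of
clients, also denoted by $A$, and the costs $f_i^A$ of opening further
facilities in Stage~II. Clients may use facilities from either stage. The
natural relaxation is
\begin{equation}\label{eq:lp2}
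\begin{array}{ll}
\text{minimize}&\displaystyle\sum_if_i^Iy_i+\sum_AP_A
\Big(\sum_if_i^Ay_{A,i}+\sum_{j\in A}\sum_ic_{ij}x_{A,ij}\Big)\\[3mm]
\text{subject to}&\sum_ix_{A,ij}=1\qquad\forall A\ \forall j\in A,\\[1mm]
&x_{A,ij}\le y_i+y_{A,i}\qquad\forall i\ \forall A\ \forall j\in A,\\[1mm]
&x,y\ge0 .
\end{array}
\end{equation}
For a feasible solution, let $F_A=\sum_i(f_i^Iy_i+f_i^Ay_{A,i})$ and
$C_A=\sum_{j\in A}\sum_ic_{ij}x_{A,ij}$. Let $COST(A)$ be the total cost, over
both stages, of the rounded solution in scenario $A$.

\subsection{Per-scenario bounds}

\paragraph{Algorithm.}
In Stage~I, present the nonzero values $y_i$ to $DS(\gamma)$, in a fixed order,
and open the accepted facilities. Once $A$ is revealed, continue the same run
with the nonzero values $y_{A,i}$, and open the newly accepted facilities in
Stage~II. Every client of $A$ uses its nearest open facility.

\paragraph{Analysis.}
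Stage~I reads only the first-stage vector $y$, so its decisions do not depend
on the scenario.

\begin{theorem}\label{thm:scenario}
For every feasible solution of (\ref{eq:lp2}), every $\gamma\ge\gamma_1$ and
every scenario $A$,
\[
E[COST(A)]\le\gamma F_A+(1+2e^{-\gamma})C_A .
\]
In particular, $E[COST(A)]\le\gamma_1(F_A+C_A)$ for $\gamma=\gamma_1$. The same
bounds, multiplied by $1+\epsilon$, are achieved in time polynomial in the
input size and $\log(1/\epsilon)$.
\end{theorem}
\begin{proof}
For fixed $A$, the offers of the two stages form a fixed sequence, so
Theorem~\ref{thm:main} applies. It bounds the expected opening cost by
$\gamma F_A$. For $j\in A$, assign $\min\{x_{A,ij},y_i\}$ to the first-stage
offer of facility $i$ and the rest of $x_{A,ij}$ to its second-stage offer.
These amounts sum to $1$, and none exceeds the value of its offer. With
$g(r)=r$, the theorem bounds the expected connection cost of $j$ by
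$(1+2e^{-\gamma})\sum_ic_{ij}x_{A,ij}$. The last assertion follows from
Lemma~\ref{lem:impl} with $V=\F\cup\C$.
\end{proof}

Since the rounding never enumerates scenarios, it also applies when they can
only be sampled. Suppose that $f_i^A\le\Lambda f_i^I$ for all $i$ and $A$.
Shmoys and Swamy~\cite{SS06} compute, with high probability and in time
polynomial in the input size, $\Lambda$ and $1/\epsilon$, a first-stage vector
whose optimal fractional completion is within $1+\epsilon$ of the optimum of
(\ref{eq:lp2}). We round this vector in Stage~I, and compute the completion
only for the scenario that occurs. Whenever their algorithm succeeds, our
expected cost is at most $\gamma_1+O(\epsilon)$ times the optimum.

\subsection{General expected cost}

\begin{corollary}\label{cor:general}
With explicitly listed scenarios, $2$-stage stochastic facility location has a
deterministic $(\gamma_1+\epsilon)$-approximation algorithm that runs in time
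polynomial in the input size and $\log(1/\epsilon)$. No constant ratio below
$\gamma_1$ is achievable in polynomial time unless $P=NP$. The integrality gap
of (\ref{eq:lp2}) is exactly $\gamma_1$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:scenario} with $\gamma=\gamma_1$ to an optimal solution
of (\ref{eq:lp2}), and average over $A$. This bounds the integrality gap and
gives a randomized algorithm.

Lemma~\ref{lem:impl} lists the possible first-stage sets and, for each $A$, the
possible final sets. For every listed first-stage set $S$ and every $A$, select
the cheapest listed final set whose first-stage part is $S$. Then select the
$S$ of least expected cost. The result costs no more than the randomized
solution does in expectation.

With a single scenario and $f^A=f^I$, the problem is UFL, and (\ref{eq:lp2}) is
equivalent to its standard relaxation. Both lower bounds are known for that
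case~\cite{GK,Vygen,HMM}.
\end{proof}

\subsection{More stages}

A multi-stage instance is a rooted scenario tree. Node $v$ is reached with
probability $P_v$, and it has opening costs $f_i^v$ and a set of clients. These
clients must be served by facilities opened on the path from the root to $v$.
The relaxation is the analogue of (\ref{eq:lp2}) with the constraints
$x_{v,ij}\le\sum_uy_{u,i}$, where $u$ ranges over that path.

\begin{corollary}
Theorem~\ref{thm:scenario} holds for every root-to-leaf path of a scenario tree
of any depth. Corollary~\ref{cor:general} holds for explicitly given trees of
any depth.
\end{corollary}
\begin{proof}
On reaching node $v$, present the nonzero values $y_{v,i}$ as the next offers.
For a client of $v$, divide $x_{v,ij}$ among the offers of facility $i$ on the
path to $v$, and apply Theorem~\ref{thm:main} to the prefix that ends at $v$.

To derandomize, process the nodes from the leaves upwards. At node $v$, for
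each set listed at its parent (the empty set if $v$ is the root), select the
extension listed at $v$ that minimizes the expected cost in the subtree of $v$.
By induction, this cost is at most the corresponding conditional expectation
for the randomized algorithm.
\end{proof}

\appendix
\begin{center}\Large\textbf{Appendix}\end{center}

\section{The scalar inequality}\label{app:ineq}

We prove Lemma~\ref{lem:ineq}. The number $T$ increases with $p$. Since
$2e^{-1.46}>0.46$ and $8e^{-2}>1$, we have $T>0.46$ for all $p\ge1$, and $T>1$
for $p\ge2$.

Put $R=(1+2\xi)^p$. The inequality to be proved is
\[
u(R-1)-T(e^u-1)\le T\xi^\kappa R .
\]
If $R\le1+T$, the left side is at most zero. Otherwise, define $v>0$ by
$R=1+Te^v$. The left side is maximized at $u=v$, where it equals $TN(v)$ with
\[
N(v)=ve^v-e^v+1=\sum_{k\ge2}(k-1)\frac{v^k}{k!}.
\]
Regard $h=\ln(N(v)/R)$ as a function of $\ell=\ln\xi$, on the interval where
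$R>1+T$. We must show that $h(\ell)\le\kappa\ell$. From
\[
\frac{d\ln R}{d\ell}=p(1-R^{-1/p}),\qquad
\frac{dv}{d\ln R}=\frac{R}{Te^v},\qquad N'(v)=ve^v
\]
we obtain
\begin{equation}\label{eq:hprime}
h'(\ell)=p(1-R^{-1/p})\Big(\frac{vR}{TN(v)}-1\Big)
=\frac{p(1-R^{-1/p})}{v}\cdot
\Big(\frac{v^2}{TN(v)}+\frac{v(e^v-1)}{N(v)}\Big).
\end{equation}
At $\ell=0$ we have $R=3^p$, $v=\gamma_p$ and $N(v)=Te^v+1=R$. Hence $h(0)=0$
and $h'(0)=\frac{2p}{3}(\gamma_p/T-1)=\kappa$. It remains to prove that $h$ is
concave. Since $v$ increases with $\ell$, it suffices to show that both
positive factors on the right of (\ref{eq:hprime}) are nonincreasing in $v$.

\paragraph{The second factor.}
The power series shows that $v^2/N(v)$ decreases. Also,
\[
\frac{v(e^v-1)}{N(v)}=1+\frac{e^v-1-v}{N(v)} .
\]
The quotient $N(v)/(e^v-1-v)$ is the mean of $k-1$ when $k\ge2$ has weight
$v^k/k!$. Its derivative with respect to $\ln v$ is the variance of $k$, so it
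increases with $v$. Thus the second factor decreases.

\paragraph{The first factor.}
Let $B(v)=p(1-R^{-1/p})$. Since $dR/dv=R-1$, we have
$B'(v)=R^{-1/p}(1-1/R)$. So $B(v)/v$ is nonincreasing provided that
\begin{equation}\label{eq:B}
\frac{B(v)}{B'(v)}=\frac{p(R^{1/p}-1)}{1-1/R}\ \ge\ v .
\end{equation}

\noindent\textbf{Case 1:} $p\ge2$. Then $T>1$, so
$p(R^{1/p}-1)\ge\ln R\ge v$, and (\ref{eq:B}) follows.

\smallskip\noindent\textbf{Case 2:} $1\le p<2$. For fixed $R$, the quantity
$p(R^{1/p}-1)$ is nonincreasing in $p$. Therefore
\[
\frac{B(v)}{B'(v)}\ge\frac{2(\sqrt R-1)}{1-1/R}=\frac{2R}{\sqrt R+1}\ge\sqrt R .
\]
On $v\ge0$, the function $(v^2-1)e^{-v}$ is largest at $v=1+\sqrt2$, where its
value is below $0.44<T$. Hence $R=1+Te^v\ge v^2$, and (\ref{eq:B}) follows.
\hfill$\Box$

\section{A polynomial-time implementation}\label{app:impl}

We prove Lemma~\ref{lem:impl} with $1+O(\epsilon)$ in place of $1+\epsilon$,
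which suffices. We may assume that $\epsilon$ is a power of $1/2$ and that some
distance in $V$ is positive.

\paragraph{Algorithm.}
Compute a rational
$\gamma'\in[(1+\epsilon)\gamma_p,(1+2\epsilon)\gamma_p]$, and for every
distance $r$ in $V$ a rational $\psi(r)\in[r^\kappa,(1+\epsilon)r^\kappa]$.
Polynomially many bits suffice for these numbers. Let $\psi_{\min}$ and
$\psi_{\max}$ be the least and the greatest positive value of $\psi$. Run
Steps~1 and~2 with $\overline y_i=\gamma'y_i$. During these steps the accepted
set is empty or a singleton, so its distribution is easy to list. In Step~4,
round $\gamma-\gamma_p$ up to a rational, by at most $\epsilon$.

For $i>b$, let $\mu$ be the listed distribution of $S_{i-1}$. If $i$ is
saturated, put $z_i=1/\psi_{\min}$. Otherwise, find the least solution of the
piecewise linear equation $E_\mu[\min\{1,z\psi(D_i)\}]=\overline y_i$. It is at
most $1/\psi_{\min}$. Obtain $z_i$ by rounding it up to a multiple of
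$\epsilon y_i/\psi_{\max}$, which raises the expectation by at most
$\epsilon y_i$. In both cases, the length of $z_i$ has a polynomial bound that
does not depend on $\mu$.

Put $\rho(S)=\min\{1,z_i\psi(c(i,S))\}$. Consider the following system, with
one variable $\nu_S$ for each $S$ in the support of $\mu$:
\begin{equation}\label{eq:system}
0\le\nu_S\le\mu(S),\qquad
\sum_{S:\,c(v,S)=r}\nu_S=\sum_{S:\,c(v,S)=r}\mu(S)\rho(S)
\quad\text{for all $v\in V$ and all $r$}.
\end{equation}
It has at most $|V|^2$ nontrivial equations, and $\nu_S=\mu(S)\rho(S)$ is a
solution. Compute a vertex $\nu$ of this polytope. If the current set is $S$,
accept $i$ with probability $\nu_S/\mu(S)$. The new distribution has mass
$\nu_S$ on $S\cup\{i\}$ and mass $\mu(S)-\nu_S$ on $S$. No earlier decision is
changed.

\paragraph{Running time.}
At a vertex, at most $|V|^2$ variables lie strictly between their bounds. Every
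other set has a single successor, so the support grows by at most $|V|^2$ per
offer. By Cramer's rule, a common denominator of the new distribution is the
product of three numbers: a common denominator of $\mu$, one of the values
$\rho(S)$, and the absolute determinant of a $0/1$ matrix of order at most
$|V|^2$. The last two have polynomial length, independently of $\mu$. Thus the
support and the lengths of the numbers grow only additively, by a polynomial
amount per offer.

\paragraph{Analysis.}
The equations in (\ref{eq:system}) with $v=j$ say that
\[
\Pr[i\in S_i\mid X_{i-1}=r]=E[\rho(S_{i-1})\mid X_{i-1}=r].
\]
Hence Lemma~\ref{lem:sandwich} holds with its upper bound multiplied by
$1+\epsilon$. Summing over $r$ gives $\pi_i=E_\mu[\rho(S)]$. So
$\pi_i\le(\gamma'+\epsilon)y_i$ for every offer, and $\pi_i\ge\gamma'y_i$ for
every unsaturated offer. If $i$ is saturated, the equations for its own
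location force $\nu_S=\mu(S)$ whenever $c(i,S)>0$. Thus $c(i,S_i)=0$ with
probability one.

The proofs of Lemmas~\ref{lem:near} and~\ref{lem:far} use Step~3 only through
Lemma~\ref{lem:sandwich}. Lemma~\ref{lem:far} is therefore unchanged, and the
sum on the right of Lemma~\ref{lem:near} is multiplied by $1+\epsilon$. The
right side of (\ref{eq:sum}) becomes $a+(1+\epsilon)Ta\le\gamma'a$, while the
sum on its left is at least $\gamma'(a-C)$. Hence $E[G_t]\le\gamma'C$. The
coupling for Step~4 remains valid, because its acceptance probabilities have
only increased. Both bounds of Theorem~\ref{thm:main} thus hold up to a factor
$1+O(\epsilon)$.
\hfill$\Box$

\end{document}
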